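# Fully Dynamic Approximate Shortest Paths on Weighted Undirected Graphs in Matrix-Inverse Update Time

Claude

*Autonomous unpublished manuscript*

## Abstract

In the fully dynamic shortest paths problem, distances in an $n$-node graph have to be maintained while edges are inserted and deleted. In *unweighted* undirected graphs, a $(1+\epsilon)$-approximation costs no more than maintaining a matrix inverse: van den Brand, Forster, and Nanongkai's line of algebraic work culminated in worst-case update time $O(n^{1.407})$ for an $s$–$t$ distance and $O(n^{1.529})$ for single-source distances [van den Brand, Forster, and Nazari, FOCS 2022]. For *weighted* graphs the best bounds have remained near $n^{1.82}$.

In this paper we close this gap. We give a deterministic $(1+\epsilon)$-approximation algorithm for weighted undirected graphs that matches both unweighted bounds up to a factor of $n^{o(1)}$, again in the worst case. Within the single-source bound it also reports approximate shortest paths and answers distance queries for arbitrary pairs in time $n^{0.529+o(1)}$.

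Our approach builds on the decremental algorithm of Henzinger, Krinninger, and Nanongkai [JACM 2018], in which a hop set and a bounded-depth distance structure maintain each other. We make this interplay work without monotone distances. The main tool is a hop set that can be repaired repeatedly, where a batch of $K$ arbitrary updates causes only $Kn^{o(1)}$ changes to the underlying matrix.

## 1 Introduction

We consider an undirected graph $G$ on $n$ nodes with integer edge weights from $1$ to $W$. A *fully dynamic* shortest paths algorithm supports the following operations.

- **Update**$(u,v,x)$: set the weight of the edge $(u,v)$ to $x\in\{1,\dots,W,\infty\}$. This covers insertions, deletions, and weight changes.
- **Distance**$(u,v)$: return a number between $\operatorname{dist}_G(u,v)$ and $(1+\epsilon)\operatorname{dist}_G(u,v)$.

We also consider queries for all distances from one node, for all pairs, and for a path. All our time bounds are worst-case bounds per operation. In this introduction $\epsilon$ is constant and $W$ is polynomial in $n$.

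**Related Work.** Dijkstra's algorithm solves the single-source problem from scratch in time $O(n^2)$. Demetrescu and Italiano [DI04] maintain all exact distances in amortized time $\tilde O(n^2)$. Much smaller update times are known if a large constant approximation factor is acceptable [FGNS23, HLS24]. For the factor $1+\epsilon$ on dense graphs, the subquadratic algorithms follow Sankowski [San04, San05] and maintain the inverse of a polynomial matrix.

Such an inverse can be maintained in time $O(n^{1.407})$ if single entries are queried, and in time $O(n^{1.529})$ if rows are queried [BNS19]. It gives only distances along paths with few edges, because the running time grows with the number $h$ of edges allowed.

In unweighted undirected graphs this is no real restriction, since long distances can be read from a sparse emulator or spanner [BHP+21]. Van den Brand, Forster, and Nazari [BFN22] used this to match the two bounds above deterministically. Alokhina and van den Brand [AB24] extended the second bound to reporting an $s$–$t$ path.

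In weighted graphs the additive error of an emulator grows with the edge weights, and this approach fails. The known algorithms [BN19, BK23, AB24], which also handle directed graphs, instead combine a polynomially large $h$ with a hitting set of about $n/h$ nodes. They are therefore polynomially slower than the matrix inverse they maintain. We are not aware of better bounds for weighted undirected graphs, and it has been open whether weights have to cost a polynomial factor there.

The natural replacement for an emulator is a *hop set* [Coh00], a set of shortcuts that gives every pair a nearly shortest path with few edges. Henzinger, Krinninger, and Nanongkai [HKN18] maintained hop sets under edge deletions; see also [ŁN22]. These algorithms need distances to change in one direction only. Bernstein's fully dynamic algorithm [Ber09] recomputes its hop set after every update.

**Our Results.** We show that weights cost only a subpolynomial factor. Let $\omega(a,b,c)$ be the exponent for multiplying an $n^a\times n^b$ matrix by an $n^b\times n^c$ matrix. For $0\le\nu\le\mu\le1$ put

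$$\tau=n^{\omega(1,\mu,1)-\mu}+n^{\omega(1,\mu,\nu)-\nu}+n^{\mu+\nu}.\tag{1}$$

This is the update time of the dynamic matrix inverse in [BNS19]. Our algorithm is deterministic and has update time $\tau n^{o(1)}$. It answers a query for one pair in time $n^{\mu+\nu+o(1)}$ and a single-source query in time $n^{1+\mu+o(1)}$ (Theorem 6.1). The exponents of the time per update compare as follows.

| Maintained object | Unweighted, known | Weighted, known | Weighted, this paper |
|---|---|---|---|
| $s$–$t$ distance | 1.407 [BFN22] | about 1.82 [BN19] | **1.407** |
| Single-source distances | 1.529 [BFN22] | about 1.82 [BN19, BK23] | **1.529** |
| $s$–$t$ path | 1.529 [AB24] | about 1.82 [AB24] | **1.529** |

With update time $n^{1.529+o(1)}$ we also answer queries for arbitrary pairs in time $n^{0.529+o(1)}$. To our knowledge this trade-off is new even for unweighted graphs. With update time $n^{2+o(1)}$ we maintain all distances explicitly.

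For comparability, the numerical exponents use the matrix multiplication bounds of [LU18], as the earlier papers do. Faster multiplication, such as the recently announced $\omega\le9/4$ [Ope26], improves all three columns. If $\omega=2$, our exponents become $5/4$, $3/2$, and $3/2$.

**Outline.** Section 2 fixes notation and Section 3 explains the ideas. Section 4 obtains bounded-hop distances from a matrix inverse. Section 5 uses bounded-hop distances to repair a hop set. Section 6 combines the two into the dynamic algorithm, and Section 7 lists open problems.

## 2 Preliminaries

We assume $n\ge4$ and $0<\epsilon\le1$. Logarithms are binary unless a base is given. The *hops* of a path are its edges, and $w(\pi)$ is the weight of a path $\pi$. We write $\operatorname{dist}_G(v,T)=\min_{t\in T}\operatorname{dist}_G(v,t)$.

A *star* $\sigma$ consists of a center $c_\sigma\in V$ and a set of edges $(c_\sigma,u)$ with real weights at least $1$. For a set $H$ of stars, $G\cup H$ is the multigraph containing the edges of $G$ and of all the stars. Our hop sets are sets of stars.

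We use the parameters

$$\xi=\frac{\log(nW)}{\epsilon},\qquad k=\left\lceil\Big(\frac{\log n}{\log\xi}\Big)^{1/3}\right\rceil,\qquad \theta=\frac1{\lceil 10k/\epsilon\rceil}.$$

They satisfy $1/\theta=O(\xi)$ and

$$(1+\theta)^{3k+2}\le e^{\epsilon/2}\le1+\epsilon\le2.\tag{2}$$

The notation $\hat O(\cdot)$ hides factors polynomial in

$$n^{1/k}\xi^{k^2}=2^{O(\log^{2/3}n\,\log^{1/3}\xi)}\,\xi^{O(1)}.$$

This quantity is $n^{o(1)}$ whenever $\xi=n^{o(1)}$.

We let $\omega(a,b,c)$ denote an exponent achieved by a fixed bilinear algorithm over the rationals. It is symmetric in its arguments. Integer matrices of the corresponding dimensions with $\hat O(1)$-bit entries can then be multiplied in time $\hat O(n^{\omega(a,b,c)})$. Larger matrices are cut into blocks. We fix $\mu$ and $\nu$ and define $\tau$ by (1). Since $\omega(1,\mu,\nu)\ge1+\nu$, we have $\tau\ge n$.

Our data structures are *persistent*: applying a batch of changes creates a new version and leaves the old one intact. A version may point to data of its ancestors. Every version will have $O(k)$ ancestors, so an edge weight can be looked up in time $\hat O(1)$ by searching the sorted lists of changes and the initial adjacency matrix.

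## 3 Technical Overview

**General Idea.** The algorithm of [HKN18] runs a cycle. A hop set makes all relevant paths short in hops. After rounding, a structure for small integer distances then approximates all distances. These distances in turn define the next hop set. In [HKN18] the structure is a monotone Even–Shiloach tree, and each turn of the cycle extends the range of distances.

We use a matrix inverse as the structure, and each turn of our cycle absorbs a batch of updates. A changed matrix entry costs time about $\tau$. We can therefore afford only $n^{o(1)}$ changed entries per update, including all changes to the hop set.

**Discarding Stars.** As in [HKN18], the shortcuts join a center to the nodes of a ball around it. We choose the balls so that every node lies in few of them. When an edge is updated, we discard the stars whose balls contain one of its endpoints. A small gadget lets us switch off a whole star by changing two matrix entries.

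**Repairing the Hop Set.** Call the endpoints of updated edges and the centers of discarded stars *terminals*. A subpath that is far from all terminals, relative to its own weight, is still served by the old hop set. A path that comes close to a terminal can be rerouted through it at little cost. Chechik, Cohen, Fiat, and Kaplan [CCFK17] used such rerouting for edge failures.

It follows that every distance is approximated by a sequence of few-hop paths between terminals. We read the weights of these paths from the inverse, obtain a graph $\Gamma$ on the terminals, and build a static hop set for $\Gamma$. It has few edges because there are few terminals.

**Repairing Again.** The new shortcuts stand for paths through arbitrary nodes, and the next batch may break them. Two facts allow us to continue.

1. Although the new balls are chosen by counting terminals only, *every* node of $G$ lies in few of them.
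2. We never need to list these balls. The repaired hop set itself lets us find the balls that contain a given node.

Each repair multiplies the stretch by only $(1+\theta)^3$ and the number of hops by $\xi^{O(k)}$. So we can afford $k$ nested repairs, and we schedule them on $k$ time scales. Hierarchies of terminals over time scales also appear in dynamic vertex sparsifiers [CGH+20, FGNS23], where each level loses at least a constant factor in stretch. We avoid that loss by keeping all edges of $G$ and asking the hierarchy to reduce hops only.

## 4 From Matrix Inverses to Bounded-Hop Distances

This section provides the distance structure. Its ingredients are known: weight rounding as in [Ber09, HKN18], deterministic counting of walks as in [BFN22], and the two-level representation of [BNS19]. We give a proof because we need persistence, batches, and Property A5.

A *batch* may update edges of $G$, remove stars, and add stars. Its *size* is the number of updated edges, removed stars, added stars, and edges of added stars.

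**Proposition 4.1.** *Fix $h_{\max}=\hat O(1)$. Consider pairs $(G,H)$ obtained from an initial pair by at most $2k$ batches, each of size $\hat O(n)$, where the initial $H$ has $\hat O(n)$ stars and edges. There is a deterministic persistent data structure whose versions define symmetric estimates $\delta_h(u,v)$, for $1\le h\le h_{\max}$, with the following properties.*

- **A1** *If $\delta_h(u,v)<\infty$, then $G\cup H$ has a $u$–$v$ path with at most $6h/\theta$ hops and weight at most $\delta_h(u,v)$. Such a path can be found in time $\hat O(n^{1+\mu})$.*
- **A2** *If $G\cup H$ has a $u$–$v$ path with at most $h$ hops and weight $x\le2nW$, then $\delta_h(u,v)\le(1+\theta)x$.*
- **A3** *Initialization takes time $\hat O(n\tau)$. A batch of size $K\ge1$ takes time $\hat O(K\tau)$.*
- **A4** *One estimate can be computed in time $\hat O(n^{\mu+\nu})$, all estimates from one node in time $\hat O(n^{1+\mu})$, and all estimates in time $\hat O(n^{\omega(1,\mu,1)})$.*
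- **A5** *A set $T\subseteq V$ can be* registered *with a version in time $\hat O(|T|\tau)$. Afterwards, for any node $x$, the estimates $\delta_h(t,x)$ for all $t\in T$ can be computed in time $\hat O(\tau)$.*

### 4.1 Rounding

For every power of two $\varphi$ between $\theta/(4h_{\max})$ and $nW$ we keep a directed graph $D_\varphi$. There are $\hat O(1)$ such graphs. Each has $N=\hat O(n)$ nodes: the nodes of $V$, and two nodes $\sigma^-,\sigma^+$ for each star, taken from a pool of initially isolated nodes. The arcs are as follows.

- An edge of $G$ of weight $x$ gives two opposite arcs of length $\lceil x/\varphi\rceil$.
- A star $\sigma$ gives arcs $\sigma^-\to c_\sigma$ and $c_\sigma\to\sigma^+$ of length $1$.
- An edge $(c_\sigma,u)$ of $\sigma$ of weight $x$ gives arcs $u\to\sigma^-$ and $\sigma^+\to u$ of length $\lceil x/\varphi\rceil$.

To remove $\sigma$ we delete only $\sigma^-\to c_\sigma$ and $c_\sigma\to\sigma^+$. A batch of size $K$ thus changes $O(K)$ arcs. We define

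$$\delta_h(u,v)=\min\{\varphi\cdot\operatorname{dist}_{D_\varphi}(u,v)\ :\ \operatorname{dist}_{D_\varphi}(u,v)\le6h/\theta\},$$

where the minimum is over $\varphi$ and is $\infty$ if no $\varphi$ qualifies. The estimate is symmetric in $u$ and $v$.

**Lemma 4.2.** *Property A2 holds, and the path in Property A1 exists.*

*Proof.* A path of length $\ell$ in $D_\varphi$ between nodes of $V$ corresponds to a path in $G\cup H$ with at most $\ell$ hops and weight at most $\varphi\ell$. This gives the path in A1.

For A2 we may assume $u\ne v$, so $x\ge1$. Choose $\varphi$ with $\theta x/(4h)<\varphi\le\theta x/(2h)$. The corresponding path in $D_\varphi$ has length at most $x/\varphi+2h\le6h/\theta$. Multiplying this length by $\varphi$ gives at most $x+2h\varphi\le(1+\theta)x$. ∎

It remains to provide the distances up to $L=6h_{\max}/\theta$ in each $D_\varphi$.

### 4.2 Representation of the Inverse

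We compute with polynomials in $X$ modulo $X^{L+1}$, with coefficients modulo a power of two between $2N^L$ and $4N^L$. Ring elements have $\hat O(1)$ bits, and a matrix product over this ring reduces to $\hat O(1)$ integer matrix products.

Let $A[x,y]=X^\ell$ if $D_\varphi$ has an arc $x\to y$ of length $\ell$, and $A[x,y]=0$ otherwise. Put $P=(I-A)^{-1}=\sum_{i=0}^LA^i$. The coefficient of $X^\ell$ in $P[x,y]$ is the number of walks of length $\ell$ from $x$ to $y$. This number is at most $N^L$, so it is represented exactly. The lowest nonzero term of $P[x,y]$ therefore gives the distance if it is at most $L$.

More generally, any matrix $I-B$ with all entries of $B$ divisible by $X$ can be inverted with $O(\log L)$ products, using $\prod_i(I+B^{2^i})$.

A list $J$ of arc changes subtracts a matrix $YZ$ from $A$. For a change of the arc $x\to y$, the column of $Y$ is the unit vector of $x$ times the old entry minus the new entry. The matching row of $Z$ is the unit vector of $y$. All entries of $Y$ are divisible by $X$. If $P_1$ is the inverse before these changes, the Sherman–Morrison–Woodbury identity gives

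$$P=P_1-P_1YM^{-1}ZP_1,\qquad M=I+ZP_1Y.\tag{3}$$

A version stores:

- an $N\times N$ matrix $P_0$;
- an $N\times r$ matrix $F$ and an $r\times N$ matrix $F'$, where $r=O(kn^\mu)$ and $P_1=P_0-FF'$;
- a list $J$ of $O(kn^\nu)$ changes, together with $M^{-1}$.

### 4.3 Running Time Analysis

**Lemma 4.3.** *Properties A4 and A5 and the time bound in A1 hold. Moreover, any $K\ge n^\nu$ rows or columns of $P$ or $P_1$ can be computed in time $\hat O(K\tau)$.*

*Proof.* For index sets $U$ and $U'$, first compute $B=P_1[U,\cdot]\,YM^{-1}$. This needs only $|J|$ columns of $P_1[U,\cdot]$. By (3),

$$P[U,U']=P_1[U,U']-B\,(ZP_0[\cdot,U'])+\big(B\,(ZF)\big)F'[\cdot,U'].$$

Multiplication by $Z$ just selects rows. If $|U|=1$, naive evaluation takes time $\hat O(n^{\mu+\nu}+n^\mu|U'|)$. This gives the first two bounds of A4. For the third, multiply out $P_0-FF'$ and then (3).

If $|U|=\lceil n^\nu\rceil$, every product above has dimensions at most $\hat O(n^\nu)\times\hat O(n^\mu)\times\hat O(n)$. These rows thus cost $\hat O(n^{\omega(1,\mu,\nu)})=\hat O(n^\nu\tau)$. Working in blocks gives the claim about $K$ rows. Columns are handled by the transposed computation, and $P_1$ is the case of an empty list.

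For A5, if $|T|\ge n^\nu$ we store the rows of $T$. A query then reads $|T|\le n\le\tau$ entries. If $|T|<n^\nu$ we store nothing, since the first bound above, applied with $U=\{x\}$ and $U'=T$, is $\hat O(\tau)$.

For A1, compute the row of $u$ for the value of $\varphi$ that attains the minimum. Then trace a shortest path back from $v$. Each of the at most $L$ steps scans the $N$ nodes for a predecessor. ∎

**Lemma 4.4 (Property A3).** *Initialization takes time $\hat O(n\tau)$, and a batch of $K=\hat O(n)$ arc changes takes time $\hat O(K\tau)$.*

*Proof.* Initially we compute $P_0=P$ with $O(\log L)$ square products. Each costs $\hat O(n^{1-\mu}n^{\omega(1,\mu,1)})=\hat O(n\tau)$. For a batch we distinguish three cases.

*Case 1: $K<n^\nu$.* We append the batch to $J$. The matrix $M$ gains $\hat O(Kn^\nu)$ entries, each computable in time $\hat O(n^\mu)$. The Schur complement of the old block is congruent to $I$ modulo $X$, so the block inversion formula yields the new $M^{-1}$ in time $\hat O(Kn^{2\nu})$. The matrices $P_0,F,F'$ are shared with the old version.

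*Case 2: $n^\nu\le K\le n^\mu$.* We append the batch to $J$, which then has length $\hat O(K)$. We compute $P_1Y$ and $ZP_1$ by Lemma 4.3, then $M^{-1}$ and $P_1YM^{-1}$. These products have dimensions at most $N\times\hat O(n^\mu)\times\hat O(K)$. They cost $\hat O(Kn^{-\nu}n^{\omega(1,\mu,\nu)})=\hat O(K\tau)$. We append $P_1YM^{-1}$ to a copy of $F$ and $ZP_1$ to a copy of $F'$, and we empty $J$. Copying costs $\hat O(n^{1+\mu})=\hat O(n^\nu\tau)$.

*Case 3: $K>n^\mu$.* We proceed as in Case 2, then multiply out $P_0-FF'$ to get a new $P_0$, and set $r=0$. The products have dimensions at most $\hat O(n)\times\hat O(K)\times\hat O(n)$. They cost $\hat O(Kn^{-\mu}n^{\omega(1,\mu,1)})=\hat O(K\tau)$.

The list $J$ contains only changes from batches of Case 1, and $r$ counts only changes from batches of Cases 1 and 2. As there are at most $2k$ batches, the bounds on $|J|$ and $r$ are preserved. ∎

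This proves Proposition 4.1.

## 5 From Bounded-Hop Distances to Hop Sets

We now show how the structure of Section 4 repairs the hop set on which it runs. Set

$$C=\frac{100}\theta,\qquad\Lambda=\lfloor\log_{4/3}(nW)\rfloor+1,\qquad\eta=\frac{\theta}{8\Lambda},\qquad\alpha_i=(1+\theta)^{3i+1},$$

$$h_0=C^k,\qquad h_i^*=\frac{6h_i}{\eta},\qquad h_{i+1}=(C^k+2)\,\frac{6h_i^*}{\theta}.$$

Then $h_k=\xi^{O(k^2)}=\hat O(1)$. We use Proposition 4.1 with $h_{\max}=h_k$.

**Proposition 5.1.** *There is a deterministic persistent data structure whose versions, called* states, *have a depth $i\in\{0,\dots,k\}$. A state for a graph $G$ contains a set $H$ of stars with $\hat O(n)$ edges and a version of Proposition 4.1 for $(G,H)$. It has the following properties.*

- **B1** *Every edge $(c,u)$ of $H$ has weight at least $\operatorname{dist}_G(c,u)$.*
- **B2** *Any two nodes $u,v$ that are connected in $G$ are joined in $G\cup H$ by a path with at most $h_i$ hops and weight at most $\alpha_i\operatorname{dist}_G(u,v)$.*
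- **B3** *A state of depth $0$ can be built in time $\hat O(n\tau)$. Given a state of depth $i<k$ and $1\le K=\hat O(n)$ edge updates, a state of depth $i+1$ for the updated graph can be built in time $\hat O(K\tau)$.*

By A1, A2, and (2), Properties B1 and B2 imply that a state of depth $i$ satisfies

$$\operatorname{dist}_G(u,v)\le\delta_{h_i}(u,v)\le(1+\epsilon)\operatorname{dist}_G(u,v)\le2\operatorname{dist}_G(u,v).\tag{4}$$

### 5.1 Stars in a Static Graph

We first construct a static hop set. It is a deterministic variant of the ball-based constructions in [TZ06, HKN18], and the ball growing is close to the covering of [BPS21]. What we need beyond the hop bound is the packing property S2.

**Lemma 5.2.** *Let $\Gamma$ be an undirected graph on a set $T$ of at most $n$ nodes, with weights at least $1$ and all finite distances at most $2nW$. In time $\hat O(|T|^2)$ we can compute a set of $\hat O(|T|)$ stars with $\hat O(|T|)$ edges in total. Each star $\sigma$ has a radius $\rho_\sigma$, and it has an edge of weight $\operatorname{dist}_\Gamma(c_\sigma,u)$ to every $u\ne c_\sigma$ within distance $\rho_\sigma$ of $c_\sigma$. Moreover:*

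- **S1** *Any two connected nodes are joined, using edges of $\Gamma$ and of the stars, by a path with at most $C^k$ hops whose weight is at most $1+\theta$ times their distance.*
- **S2** *If a set of these stars satisfies $\operatorname{dist}_\Gamma(c_\sigma,c_{\sigma'})\le4(\rho_\sigma+\rho_{\sigma'})$ for all its members $\sigma,\sigma'$, then it has $\hat O(1)$ members.*

*Proof.* All balls and distances in this proof refer to $\Gamma$. We treat each *scale* $R=1,2,4,\dots,2^{\lceil\log(2nW)\rceil}$ separately. Put $r_j=RC^{j-k}$ for $0\le j\le k$.

Initially no node is covered. While some node $c$ is uncovered, find the smallest $j\ge0$ with

$$|\operatorname{Ball}(c,r_{j+1})|\le n^{(j+1)/k}.$$

Such a $j\le k-1$ exists. Create a star of *class* $j$ with center $c$ and radius $r_{j+1}/10$. Declare all nodes of $\operatorname{Ball}(c,2r_j)$ covered by this star.

Call $\operatorname{Ball}(c,r_j)$ the *core* of the star. It has at least $n^{j/k}$ nodes, by the minimality of $j$ if $j\ge1$ and trivially if $j=0$. Centers of the same scale and class are more than $2r_j$ apart, so their cores are disjoint. Hence the sizes of the balls $\operatorname{Ball}(c,r_{j+1})$ sum to at most $n^{1/k}|T|$ for each scale and class. This bounds the number of stars and edges. It also bounds the time, as Dijkstra's algorithm explores each ball in time $O(|T|)$ per node.

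*S2.* Consider the members of one scale and one class $j$, and let $c$ be the center of one of them. Their cores lie within distance $8r_{j+1}/10+r_j\le r_{j+1}$ of $c$. The cores are disjoint, so there are at most $n^{(j+1)/k}/n^{j/k}=n^{1/k}$ such members. There are $O(k\log(nW))$ choices of scale and class.

*S1.* Let $\pi$ be a shortest path of weight $\ell\ge1$, and use the scale with $\ell\le R<2\ell$. We follow $\pi$ in rounds. Suppose that the current node $u$ is covered by a star of class $j$ with center $c$. Let $u'$ be the last node of $\pi$ within distance $r_{j+1}/20$ of $u$. Then

$$\operatorname{dist}(c,u')\le2r_j+r_{j+1}/20\le r_{j+1}/10.$$

So the star takes us from $u$ to $u'$ in at most two hops, with weight at most $\operatorname{dist}(u,u')+4r_j$. Unless $u'$ is the end of $\pi$, we also traverse the next edge of $\pi$.

A round that traverses this edge advances by more than $r_{j+1}/20$, so its error is at most $80/C$ times its advance. There are at most $20\ell/r_1\le20C^{k-1}$ such rounds. There is at most one other round, and its error is at most $4r_{k-1}\le8\ell/C$. The total error is at most $88\ell/C\le\theta\ell$. The number of hops is at most $60C^{k-1}+2\le C^k$. ∎

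### 5.2 Algorithm Description

**Depth 0.** Apply Lemma 5.2 to $\Gamma_0=G$, with $T_0=V$. Initialize Proposition 4.1 with the resulting stars and register $T_0$. Properties B1 and B2 follow from Lemma 5.2.

**From depth $i$ to depth $i+1$.** Let $G_0,\dots,G_i=G$ be the graphs of the ancestors of the given state and of the state itself. Let $G'$ be the updated graph. For $j\le i$ and $x\in V$, define

$$\operatorname{Hit}_j(x)=\{\sigma\text{ created at depth }j\ :\ \delta_{h_j}(c_\sigma,x)\le2\rho_\sigma\}.$$

Here the estimate is taken in the *ancestor state of depth $j$*. The repair has four steps.

1. For each endpoint $x$ of an updated edge and each $j\le i$, compute $\operatorname{Hit}_j(x)$. Discard all stars of $H$ that occur in these sets, and call the remaining set $H^-$. Let $T=T_{i+1}$ consist of the endpoints of the updated edges and the centers of the discarded stars.
2. Apply one batch to obtain a version for $(G',H^-)$, and register $T$ with it. Let $\Gamma=\Gamma_{i+1}$ be the graph on $T$ whose edge weights are the finite estimates $\delta_{h_i^*}(a,b)$, $a\ne b$, of this version.
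3. Apply Lemma 5.2 to $\Gamma$. Let $H'$ consist of $H^-$ and the new stars.
4. Apply a second batch to obtain a version for $(G',H')$, and register $T$ with it. This version belongs to the new state.

A state of depth $i$ has gone through $2i\le2k$ batches, as Proposition 4.1 requires.

### 5.3 Analysis of Approximation Guarantee

We argue by induction on the depth. So assume that B1 and B2, and hence (4), hold for the given state and its ancestors.

**Lemma 5.3.** *Let $\sigma\in H^-$ be created at depth $j$. Every path of $G_j$ that starts at $c_\sigma$ and has weight at most $\rho_\sigma$ is present in $G'$ with the same weight. In particular, B1 holds for $(G',H^-)$.*

*Proof.* Every node $x$ on such a path has $\delta_{h_j}(c_\sigma,x)\le2\rho_\sigma$ in the state of depth $j$, by (4). Thus $\sigma\in\operatorname{Hit}_j(x)$. If an update after depth $j$ had $x$ as an endpoint, then $\sigma$ would have been discarded. So the path is unchanged.

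An edge $(c_\sigma,u)$ of $\sigma$ has weight at most $\rho_\sigma$. By B1 at depth $j$, the graph $G_j$ has a $c_\sigma$–$u$ path of no greater weight. This path is present in $G'$. ∎

Next we show that the old hop set still works far away from the terminals.

**Lemma 5.4.** *Let $\pi$ be a $u$–$v$ path in $G'$ with $\operatorname{dist}_{G'}(u,T)>2w(\pi)$. Then $G'\cup H^-$ has a $u$–$v$ path with at most $h_i$ hops and weight at most $\alpha_iw(\pi)$.*

*Proof.* Both endpoints of every updated edge are in $T$. Hence a shortest path from $u$ to $T$, in either $G$ or $G'$, uses no updated edge, and $\operatorname{dist}_G(u,T)=\operatorname{dist}_{G'}(u,T)$. The path $\pi$ avoids $T$, so it is also a path of $G$.

By B2, $G\cup H$ has a $u$–$v$ path with at most $h_i$ hops and weight at most $\alpha_iw(\pi)\le2w(\pi)$. By B1, all its nodes are within distance $2w(\pi)$ of $u$ in $G$, so none of them is in $T$. Every updated edge and every edge of a discarded star has an endpoint in $T$. The path therefore lies in $G'\cup H^-$. ∎

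The following lemma deals with paths that do come close to terminals. Call a path *short* if it lies in $G'\cup H^-$ and has at most $h_i^*$ hops.

**Lemma 5.5.** *Let $T\subseteq T^+\subseteq V$, and let $a,b\in T^+$ be connected in $G'$. There are distinct nodes $a=t_0,t_1,\dots,t_m=b$ in $T^+$ and short paths between consecutive ones whose total weight is at most $(1+\theta)\alpha_i\operatorname{dist}_{G'}(a,b)$.*

*Proof.* All distances refer to $G'$. Let $\gamma(a,b)$ be the minimum total weight of a sequence of short paths that leads from $a$ to $b$ and whose endpoints lie in $T^+$. Repeated endpoints can be removed from such a sequence. We prove by induction on $p\le\Lambda$ that

$$\operatorname{dist}(a,b)<(4/3)^p\quad\Longrightarrow\quad\gamma(a,b)\le\alpha_i(1+4\eta)^p\operatorname{dist}(a,b).\tag{5}$$

The lemma follows with $p=\Lambda$, because $(1+4\eta)^\Lambda\le e^{\theta/2}\le1+\theta$.

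The claim is trivial if $a=b$, and this covers $p=0$. Otherwise let $d=\operatorname{dist}(a,b)$ and $\Delta=\eta d$, and fix a shortest $a$–$b$ path. Call a node *near* if its distance to $T^+$ is at most $\Delta$. On the path, let $x$ be the last near node with $\operatorname{dist}(a,x)\le d/2$, and let $y$ be the first near node with $\operatorname{dist}(a,y)>d/2$. They exist because $a$ and $b$ are near. No inner node of the subpath $\pi$ from $x$ to $y$ is near. Let $a'$ and $b'$ be nodes of $T^+$ closest to $x$ and to $y$, respectively.

**Claim 5.6.** *There is a short $a'$–$b'$ path of weight at most $\alpha_i(w(\pi)+2\Delta)$.*

To prove the claim, consider the walk formed by a shortest $a'$–$x$ path, then $\pi$, then a shortest $y$–$b'$ path. Its weight is at most $w(\pi)+2\Delta$. We divide its nodes, apart from the first and the last, into groups of consecutive nodes.

- Every node $v$ on the $a'$–$x$ path has $\operatorname{dist}(v,T^+)=\operatorname{dist}(v,a')$, by the choice of $a'$. We group the nodes $v\ne a'$ of this path by the value of $\lfloor\log_{3/2}\operatorname{dist}(v,a')\rfloor$. A group with distances in $[z,3z/2)$ spans a subpath of weight less than $z/2$, and its distance to $T$ is at least $z$. There are at most $2\log(nW)+1$ such groups.
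- The $y$–$b'$ path is treated in the same way.
- We group the inner nodes $v$ of $\pi$ by the value of $\lfloor2\operatorname{dist}(x,v)/\Delta\rfloor$. Each group spans a subpath of weight less than $\Delta/2$, and its distance to $T$ exceeds $\Delta$. There are at most $2/\eta+1$ such groups.

Lemma 5.4 applies to the subpath of every group. We replace each of them accordingly and keep the remaining edges of the walk. The number $g$ of groups satisfies $g+1\le4\log(nW)+4+2/\eta\le3/\eta$. The result has at most $gh_i+g+1\le6h_i/\eta=h_i^*$ hops, and the weight has grown by a factor of at most $\alpha_i$. This proves the claim.

We return to (5). Both $\operatorname{dist}(a,a')$ and $\operatorname{dist}(b',b)$ are at most $d/2+\Delta\le3d/4$, so the induction hypothesis applies to these two pairs. Together with the claim we get

$$\begin{aligned}\gamma(a,b)&\le\alpha_i(1+4\eta)^{p-1}\big(\operatorname{dist}(a,a')+w(\pi)+2\Delta+\operatorname{dist}(b',b)\big)\\&\le\alpha_i(1+4\eta)^{p-1}\big(\operatorname{dist}(a,x)+w(\pi)+\operatorname{dist}(y,b)+4\Delta\big)\\&=\alpha_i(1+4\eta)^p\,d.\qquad∎\end{aligned}$$

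**Lemma 5.7.** *For all $a,b\in T$ we have $\operatorname{dist}_{G'}(a,b)\le\operatorname{dist}_\Gamma(a,b)\le2\operatorname{dist}_{G'}(a,b)$. In particular, $\Gamma$ satisfies the assumptions of Lemma 5.2.*

*Proof.* By A1 and Lemma 5.3, no edge of $\Gamma$ is lighter than the distance between its endpoints in $G'$. This gives the lower bound. For the upper bound, apply Lemma 5.5 with $T^+=T$. Each of the short paths has weight at most $2nW$, so A2 applies to it. Hence $\operatorname{dist}_\Gamma(a,b)\le(1+\theta)^2\alpha_i\operatorname{dist}_{G'}(a,b)$, and the factor is at most $2$ by (2). ∎

**Lemma 5.8 (Properties B1 and B2).** *The new state satisfies B1 and B2.*

*Proof.* B1 follows from Lemma 5.3 for the old stars and from Lemma 5.7 for the new ones.

For B2, let $u\ne v$ be connected in $G'$. Apply Lemma 5.5 with $T^+=T\cup\{u,v\}$ to obtain distinct nodes $u=t_0,\dots,t_m=v$. If $m\le2$, the concatenation of the short paths already suffices.

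Otherwise $t_1,\dots,t_{m-1}$ all lie in $T$. Let $z$ be the total weight of the short paths from $t_1$ to $t_{m-1}$. By A2, $\operatorname{dist}_\Gamma(t_1,t_{m-1})\le(1+\theta)z$. By S1 there is a $t_1$–$t_{m-1}$ path of weight at most $(1+\theta)^2z$ that consists of at most $C^k$ edges of $\Gamma$ and of the new stars. By A1, each edge of $\Gamma$ can be replaced by at most $6h_i^*/\theta$ edges of $G'\cup H^-$ without increasing the weight.

Adding the first and the last short path gives a $u$–$v$ path in $G'\cup H'$. It has at most $(C^k+2)\cdot6h_i^*/\theta=h_{i+1}$ hops. Its weight is at most $(1+\theta)^3\alpha_i\operatorname{dist}_{G'}(u,v)=\alpha_{i+1}\operatorname{dist}_{G'}(u,v)$. ∎

### 5.4 Running Time Analysis

The next lemma holds for every node $x$, whether or not it was a terminal at depth $j$. This is what allows repairs to be nested.

**Lemma 5.9.** *For every $j\le i$ and $x\in V$, the set $\operatorname{Hit}_j(x)$ has size $\hat O(1)$ and can be computed in time $\hat O(\tau)$.*

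*Proof.* Let $\sigma,\sigma'\in\operatorname{Hit}_j(x)$. By (4) and the triangle inequality through $x$,

$$\operatorname{dist}_{G_j}(c_\sigma,c_{\sigma'})\le2\rho_\sigma+2\rho_{\sigma'}.$$

Distances in $\Gamma_j$ are at most twice those in $G_j$, by Lemma 5.7 if $j\ge1$ and trivially if $j=0$. So S2 bounds the size.

The centers of the stars created at depth $j$ lie in the registered set $T_j$. By A5 we obtain their estimates to $x$ in time $\hat O(\tau)$. Testing these $\hat O(n)$ stars also takes time $\hat O(\tau)$. ∎

**Lemma 5.10 (Property B3).** *Depth $0$ takes time $\hat O(n\tau)$, and a repair after $K$ updates takes time $\hat O(K\tau)$.*

*Proof.* Depth $0$ costs $\hat O(n^2+n\tau)=\hat O(n\tau)$ by Lemma 5.2, A3, and A5.

In a repair, Step 1 takes time $\hat O(K\tau)$ and discards $\hat O(K)$ stars, by Lemma 5.9. Thus $|T|=\hat O(K)$. We record the discarded stars in a list stored with the new state. Step 2 applies a batch of size $\hat O(K)$, registers $T$, and makes $|T|$ queries of type A5. Step 3 takes time $\hat O(|T|^2)=\hat O(Kn)$ and creates $\hat O(K)$ stars and edges. Step 4 applies a batch of that size and registers $T$. Each step takes time $\hat O(K\tau)$. ∎

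Each depth adds $\hat O(n)$ edges to the hop set. This completes the proof of Proposition 5.1.

## 6 Putting Everything Together

### 6.1 Approximate Distances

It remains to schedule the repairs so that the depth never exceeds $k$. We use background rebuilding on several time scales, as in [NSW17]. Persistence makes this step short.

**Theorem 6.1.** *For every $0<\epsilon\le1$ and $0\le\nu\le\mu\le1$ there is a deterministic fully dynamic algorithm for $(1+\epsilon)$-approximate distances in undirected graphs with integer weights from $1$ to $W$. Its preprocessing time is $\hat O(n\tau)$ and its worst-case update time is*

$$\hat O(\tau)=\hat O\big(n^{\omega(1,\mu,1)-\mu}+n^{\omega(1,\mu,\nu)-\nu}+n^{\mu+\nu}\big).$$

*It answers a query for one pair in time $\hat O(n^{\mu+\nu})$, for one source in time $\hat O(n^{1+\mu})$, and for all pairs in time $\hat O(n^{\omega(1,\mu,1)})$.*

*Proof.* Let $b=\lceil n^{1/k}\rceil$ and $K_i=b^{k-i}$ for $0\le i\le k$. Then $K_k=1$ and $n\le K_0=\hat O(n)$. We use layers $0,\dots,k$, where layer $i$ holds states of depth at most $i$. The preprocessing builds a state of depth $0$ for the initial graph. It serves as the first finished state on every layer.

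Whenever the number $t$ of updates so far is a positive multiple of $K_i$, layer $i$ starts to build a state for the graph at time $t$.

- Layer $0$ builds a state of depth $0$. It obtains the graph from its previous state and the log of updates.
- A layer $i\ge1$ takes the latest finished state of layer $i-1$ and repairs it with all updates between the time of that state and $t$.

For $i<k$ the work is spread evenly over the next $K_i$ updates. Layer $k$ does its work immediately. By persistence, these computations do not interfere with each other.

At any time $t$, the latest finished state of a layer $i-1<k$ represents a time later than $t-2K_{i-1}$. A repair on layer $i$ therefore handles fewer than $2K_{i-1}$ updates. By B3, the work per update is

$$\frac{\hat O(n\tau)}{K_0}+\sum_{i=1}^k\frac{\hat O(K_{i-1}\tau)}{K_i}=\hat O(kb\tau)=\hat O(\tau).$$

After every update, layer $k$ holds a state for the current graph. If its depth is $i$, we answer queries with $\delta_{h_i}$. The approximation guarantee is (4), and the query times are those of A4. ∎

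The exponents in Section 1 come from the same parameter choices as in [BNS19, BFN22].

- Minimizing $\tau$, with $\mu\approx0.856$ and $\nu\approx0.551$, gives update and pair query time $\hat O(n^{1.407})$.
- Taking $\nu=0$ and $\mu\approx0.529$ gives update and single-source query time $\hat O(n^{1.529})$, and pair query time $\hat O(n^{0.529})$.
- Taking $\mu=\nu=0$ gives all distances in time $\hat O(n^2)$ per update.

### 6.2 Approximate Shortest Paths

To report paths we also keep a sparse subgraph of $G$ that realizes all edges of the hop set.

**Theorem 6.2.** *With worst-case update time $\hat O(\tau+n^{1+\mu})$, the algorithm of Theorem 6.1 can additionally report, for any two connected nodes $s$ and $t$, an $s$–$t$ path of weight at most $(1+\epsilon)\operatorname{dist}_G(s,t)$ in time $\hat O(n^{1+\mu})$.*

*Proof.* Every state *marks* $\hat O(n)$ pairs of nodes and inherits the marks of its ancestors. We maintain the following invariant. For every edge $(c,u)$ of $H$, the marked edges of $G$ contain a $c$–$u$ path of no greater weight.

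When Lemma 5.2 creates a star, we keep the shortest path tree of $\Gamma$ that spans the nodes of the star. These trees have $\hat O(|T|)$ edges in total. At depth $0$ they are edges of $G$, and we mark them.

In a repair, we use A1 to expand each tree edge into a path in $G'\cup H^-$ with $\hat O(1)$ hops, and we mark the edges of $G'$ on that path. This adds $\hat O(Kn^{1+\mu})$ to the time of the repair.

The invariant holds for $H^-$ by Lemma 5.3. Indeed, the marked path that a star edge received at its creation starts at the center and has weight at most the radius. The invariant then holds for the new stars as well, since each of their edges expands into marked edges and edges of $H^-$ of no greater total weight.

To answer a query, we use A1 to find an $s$–$t$ path in $G\cup H$ of weight at most $(1+\epsilon)\operatorname{dist}_G(s,t)$. We add the edges of $G$ on this path to the marked edges. By the invariant, the resulting subgraph of $G$ contains an $s$–$t$ path of no greater weight. The subgraph has $\hat O(n)$ edges, so Dijkstra's algorithm finds such a path in time $\hat O(n)$.

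The schedule from the proof of Theorem 6.1 gives the update time. ∎

## 7 Conclusion

We have shown that $(1+\epsilon)$-approximate distances in weighted undirected graphs can be maintained deterministically within the matrix-inverse bound (1), up to a subpolynomial factor. The key step is a repair of the hop set that changes few matrix entries and can be applied again to its own output.

We do not claim that (1) is optimal. The conditional lower bounds of [BNS19] rest on hinted matrix–vector conjectures, which were recently refuted for thin hints [AV26]. Sections 5 and 6 use algebra only through Proposition 4.1, so a faster implementation of that proposition carries over, down to the $\hat O(n)$ time per update spent outside it.

Two problems remain open. The first is to reduce the factor hidden in $\hat O(\cdot)$ to a polylogarithmic one. The second is to match these bounds in weighted directed graphs, where our detours to nearby terminals are not available.
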